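\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\Tp}{{\mathcal T}_{poly}}
\newcommand{\Lie}{{\mathcal L}ie_\infty}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\sC}{{\mathsf C}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\p}{\partial}
\newcommand{\ot}{\otimes}
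\newcommand{\vt}{\vartheta}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\mip}{\medskip}

\begin{document}

\title{Automorphisms of the Schouten algebra\\ beyond the Grothendieck--Teichm\"uller group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq 3$ we construct an infinite-dimensional family of exotic $\Lie$ automorphisms of the Schouten algebra of polyvector fields on $\R^d$ which do not come from the Grothendieck--Teichm\"uller group. They give globalizable formality morphisms which come from no Drinfeld associator. We also prove that all the elements $\sigma_3,\sigma_5,\ldots$ of $\grt_1$ act non-trivially as soon as $d\geq 3$, that the action of $\grt_1$ is faithful in no dimension, and that for $d\leq 2$ there are no exotic automorphisms at all.
\end{abstract}
\maketitle

\begin{center}
\sc Contents
\end{center}
{\Small
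1. Introduction

2. {\bf Deformation complex of the Schouten algebra}

3. {\bf An invariant from log-canonical Poisson structures}

4. {\bf Cocycles supported on quadratic singularities}

5. {\bf Exotic automorphisms and formality morphisms}

{\sc Appendix}: {\bf Dimensions one and two}
}

\section{Introduction}

{\bf 1.1. Statement of the result.}
Fix $d\geq 1$. We consider $\Lie$ automorphisms
$$
F=\{F_k:\odot^k\Tp(\R^d)\to\Tp(\R^d)[2-2k]\}_{k\geq 1}
$$
of the Schouten algebra such that $F_1=\mathrm{Id}$ and all $F_k$ are polydifferential operators. Their homotopy classes form a pro-unipotent group $\Aut_d$. Following Merkulov \cite{Me}, we call its non-trivial elements {\em exotic}. The Lie algebra of $\Aut_d$ is a product $\fa_d=\prod_{n\geq 1}\fa_d^n$, where $\fa_d^n$ consists of the classes of derivations with $n+1$ arguments.

Kontsevich's graph complex acts on polyvector fields \cite{Ko1}, and its zeroth cohomology is the Grothendieck--Teichm\"uller Lie algebra \cite{Wi1}. This gives a morphism
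$$
\rho_d:\ \grt_1\cong H^0(\GC_2)\longrightarrow \fa_d ,
$$
which sends the weight $n$ part $\grt_1^n$ into $\fa_d^n$. Let $\sigma_3,\sigma_5,\ldots\in\grt_1$ be the Deligne--Drinfeld elements.

\mip
{\bf Main Theorem.} {\em
\begin{itemize}
\item[(i)] For $d\leq 2$ the group $\Aut_d$ is trivial.
\item[(ii)] For $d\geq 3$ one has $\rho_d(\sigma_n)\neq 0$ for every odd $n\geq 3$.
\item[(iii)] The morphism $\rho_d$ is not injective for any $d$.
\item[(iv)] For $d\geq 3$ the image of $\rho_d$ has infinite codimension. More precisely, there is $c>0$ such that
$$
\dim\ \fa_d^n/\rho_d(\grt_1^n)\ \geq\ c\, n^{\frac{d(d-1)}{2}-1}\qquad\text{for all large } n.
$$
This bound is achieved by derivations which have constant coefficients, are $GL_d$-equivariant, and vanish when one of the arguments is a linear vector field.
\end{itemize}
Statements {\rm (ii)} and {\rm (iv)} remain true if arbitrary multilinear maps are allowed as homotopies.}

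\mip
Parts (ii) and (iv) are proved with the help of a single invariant. For a skew-symmetric matrix $s=(s_{ij})$ put
$$
\pi_s=\sum_{i<j}s_{ij}\,x_ix_j\frac{\p}{\p x_i}\wedge\frac{\p}{\p x_j},\qquad
\theta=\frac{\p}{\p x_1}\wedge\ldots\wedge\frac{\p}{\p x_d},\qquad a_i=\sum_j s_{ij}.
$$
The Poisson structure $\pi_s$ becomes constant in logarithmic coordinates, and this gives a preferred trivialization of the flow of a derivation at $\pi_s$. Once corrected by this trivialization, the derivation multiplies the Poisson cocycle $\theta$ by a polynomial $\chi\in\R[s]$. We prove two facts about $\chi$.
\begin{itemize}
\item On the image of $\grt_1^n$ it is a multiple of $a_1^n+\ldots+a_d^n$, and the multiple is non-zero for $\sigma_n$ (Theorem 3.4.1).
\item Its values on all derivations contain a non-zero {\em ideal}\, of the ring $\R[s]^{\bS_d}$ (Theorem 4.5.1).
\end{itemize}
For $d=3$ a new automorphism appears already in $\fa_3^9$, see \S 4.6.

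We draw two consequences in \S 5. In every dimension $d\geq 3$ there are formality morphisms which satisfy Kontsevich's globalization conditions and are not homotopic to any formality morphism given by graphs. Moreover, for $d\geq 4$ the Chevalley--Eilenberg cohomology of the Schouten algebra is infinite-dimensional in every degree.

\mip
{\bf 1.2. A motivation.}
Merkulov \cite{Me} proposed integral formulae for exotic automorphisms and conjectured that the Grothendieck--Teichm\"uller group has a non-trivial representation in the homotopy automorphisms of $\Tp(\R^d)$. The limit $d\to\infty$ is now well understood. Willwacher \cite{Wi1,Wi2} proved that the stable Lie algebra of homotopy derivations is $\grt_1$, up to one rescaling. Dolgushev \cite{Do} proved that homotopy classes of stable formality morphisms form a torsor over $GRT_1$. The recent proof of the Deligne--Drinfeld conjecture \cite{OA,Wi3} shows that $\grt_1$ is freely generated by the $\sigma_n$; we do not use this last result.

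A manifold has a fixed dimension, however, and much less was known in that setting. Dolgushev, Rogers and Willwacher \cite{DRW} showed that $\sigma_n$ acts on the cohomology of polyvector fields on a smooth variety through the $n$-th component of the Chern character, which can detect $\sigma_n$ only when $d\geq n$. For $d=2$ the tetrahedral flow is known to be trivial \cite{Ko1,BBK}. As far as we know, no exotic automorphism outside the image of $GRT_1$ had been found in any dimension. The Main Theorem shows that Merkulov's conjecture holds for $\rho_d$ exactly when $d\geq 3$, and that in each of these dimensions $\rho_d$ is far from being either injective or surjective.

Several of our tools are borrowed. Exponential maps are used as in formal geometry, see e.g.\ \cite{CFT}. The Poisson cohomology of $\pi_s$ is well known \cite{Mo,LM}, and the use of the curl to put quadratic bivectors into normal form goes back to \cite{DH}. The idea of passing to local cohomology in order to reverse the weights of some coordinates comes from Teleman \cite{Te}. Our model for local cohomology is Dwork's twisted de Rham complex, see \cite{DMSS}.

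\mip
{\bf 1.3. Some notation.}
Polyvector fields are functions of coordinates $x_i$ of degree $0$ and $\xi_i=\p/\p x_i$ of degree $1$, and the Schouten bracket has degree $-1$. We put
$$
O=\R[x,\xi],\qquad h_i=x_i\xi_i,\qquad h_I=\prod_{i\in I}h_i\ \ \text{for } I\subseteq[d]=\{1,\ldots,d\},
$$
so that $\pi_s=\sum_{i<j}s_{ij}h_ih_j$ and $\theta=\xi_1\cdots\xi_d$. We write $G$ for the algebraic group $GL_d$, $T$ for its diagonal torus, and $N$ for the normalizer of $T$. Weights of $T$ are called {\em multidegrees}; those of $x_i$ and $\xi_i$ are plus and minus the $i$-th basis vector of ${\mathbb Z}^d$. The field of rational functions in the $s_{ij}$ is denoted by $\F$. All dg algebras are graded commutative. For a map of complexes $A\to A'$, the relative cohomology $H(A,A')$ is the cohomology of its homotopy fibre.

\section{Deformation complex of the Schouten algebra}

{\bf 2.1. Cochains on jets.}
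Let $\fg\subset O$ be the Lie subalgebra spanned by the monomials $x^\alpha\xi_I$ with $|\alpha|+|I|\geq 2$. We call $(p,q)=(|\alpha|,|I|)$ the {\em type}\, of such a monomial. The Chevalley--Eilenberg algebra $C$ of $\fg$ is freely generated by the coefficients of a universal element of degree $2$,
$$
\Pi=\sum c_{\alpha,I}\,x^\alpha\xi_I,\qquad \delta\Pi=-\tfrac12[\Pi,\Pi].
$$
Thus morphisms of dg algebras $C\to A$ are the same as Maurer--Cartan elements $\Pi$ of $A\widehat{\ot}\fg$, and we write $\varphi(\Pi)\in A$ for the image of $\varphi\in C$.

A coefficient of type $(p,q)$ has degree $2-q$, and we give it the {\em weight}\, $q-1$. The differential preserves the weight. The {\em arity}\, of a monomial in $C$, that is, its number of factors, is the sum of its degree and its weight. In a $T$-invariant monomial one has $\sum p=\sum q$. As $T$ acts by inner derivations, the inclusion $C^T\subset C$ is a quasi-isomorphism.

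The monomials of type $(1,1)$ span $\gl_d\subset\fg$. A cochain is {\em basic}\, if it is $G$-invariant and does not involve coefficients of type $(1,1)$. The values of a basic cochain are unchanged by $G$-valued gauge transformations.

\mip
{\bf 2.2. From jets to polydifferential operators.}
Let $W\subseteq\R^d$ be open, let $(A,\delta)$ be a dg algebra, and let $\Pi$ be a Maurer--Cartan element of $A\ot\Tp(W)$. Then $A\ot\Tp(W)$ is a dg algebra with the differential $\delta_\Pi=\delta+[\Pi,\ ]$. For an element $f$ of this algebra, let $\hat f=f(x+u,\xi+\eta)$ be its Taylor series in the {\em fibre coordinates}\, $(u,\eta)$. Let $j\Pi$ be the sum of the terms of order at least $2$ in $\hat\Pi$.

The bracket of $\hat f$ with $\Pi$ in the variables $(x,\xi)$ equals its bracket with the linear part of $\hat\Pi$ in the variables $(u,\eta)$. Hence
\begin{equation}\label{taylor}
\widehat{\delta_\Pi f}=\delta_\Pi\hat f+[j\Pi,\hat f].
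\end{equation}
Since $\fg$ acts faithfully on the coordinates, this identity determines $j\Pi$. It also shows that $j\Pi$ is a Maurer--Cartan element of $\fg$ over $(A\ot\Tp(W),\delta_\Pi)$.

Let $\Def_d$ be the Chevalley--Eilenberg complex of polydifferential cochains of $\Tp(\R^d)$ with values in $\Tp(\R^d)$. We regard it as the algebra of differential polynomials in a universal Maurer--Cartan element $\Pi$, with coefficients in $\Tp(\R^d)$ and with the differential $\delta_\Pi$. In this grading $\Lie$ derivations of degree zero are cocycles of degree $2$. An example is the grading derivation $E=\Pi-\sum\xi_i\p\Pi/\p\xi_i$, which has arity $1$. The map $\varphi\mapsto\varphi(j\Pi)$ embeds $C$ into $\Def_d$ as a dg subalgebra of operators with constant coefficients.

The following statement is a form of Shapiro's lemma; compare \cite{Wi2}.

\mip
{\bf 2.2.1. Proposition.} {\em One has $H(\Def_d)=H(C)\ot\R[E]$. This space injects into the cohomology of the complex of all multilinear cochains of $\Tp(\R^d)$.}

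\begin{proof}
The algebra $\Def_d$ is freely generated over $\Tp(\R^d)$ by the coefficients of $\hat\Pi$. Those of order at least $2$ generate $C$. Those of order $1$ are $\pm\delta_\Pi x_i$ and $\pm\delta_\Pi\xi_i$. The coefficient of order $0$ can be replaced by $E$. Hence $\Def_d$ is the tensor product of $C$, of $\R[E]$, and of the de Rham algebra in the variables $(x,\xi)$. The first claim follows from the Poincar\'e lemma.

Given any multilinear cochain, restrict it to $\R\oplus\fg$, evaluate at $x=\xi=0$, and project to multidegree zero. This is a chain map to $C^T\ot\R[E]$, because the multidegree zero part is finite-dimensional in each degree and arity. Its restriction to $\Def_d$ is a quasi-isomorphism, which proves the second claim.
\end{proof}

{\bf 2.3. Homotopy classes of automorphisms.}
An automorphism with $F_1=\mathrm{Id}$ is the exponential of a unique series of degree $2$ cocycles of arities at least $2$. A homotopy is a path of automorphisms whose logarithmic derivative is a coboundary, and coboundaries form an ideal in the Lie algebra of cocycles. The differential raises the arity by exactly one. Therefore $\Aut_d=\exp\fa_d$, where $\fa_d^n$ is the part of arity $n+1$ in $H^2(\Def_d)$. In particular, $\fa_d^n$ contains the part of weight $n-1$ in $H^2(C)$.

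\mip
{\bf 2.3.1. Proposition.} {\em For fixed $d$ one has $\dim\fa_d^n\leq\exp O(n^{d/(d+1)})$.}

\begin{proof}
Let $\varphi E^j$ have degree $2$ and arity $n+1$, where $\varphi\in C^T$ is a monomial. Then $\varphi$ has arity $n+1-j$ and weight $n-1+j$, so that $\sum(p+q)=2\sum q=4n$. There are $O(k^{d-1})$ coefficients with $p+q=k$. For $0<t\leq 1$ the number of possible $\varphi$ is therefore at most
$$
e^{4nt}\prod_{k\geq 2}(1-e^{-kt})^{-O(k^{d-1})}=\exp\big(4nt+O(t^{-d})\big).
$$
Take $t=n^{-1/(d+1)}$.
\end{proof}

\section{An invariant from log-canonical Poisson structures}

In this section and the next one we assume that $d\geq 3$.

\mip
{\bf 3.1. The test family.}
Put $\p=[\pi_s,\ ]$. On elements of multidegree $\mu$ in $\F[x^{\pm1},\xi]$ this operator is, up to sign, the multiplication by $\sum_j(s\mu)_jh_j$.

\mip
{\bf 3.1.1. Lemma.} {\em The cohomology of $(\F\ot\fg,\p)$ has a basis consisting of the elements $h_I$ with $I\neq\emptyset$, of $\theta$, and of the elements $\p x_i$ and $\p\xi_i$ with $i\in[d]$.}

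\begin{proof}
The part of multidegree $\mu\in{\mathbb Z}_{\geq -1}^d$ in $\F\ot O$ is free of rank one over the exterior algebra on those $h_j$ for which $\mu_j\geq 0$, and the other $h_j$ act on it by zero. It is therefore acyclic unless $(s\mu)_j=0$ whenever $\mu_j\geq 0$. As the $s_{ij}$ are independent variables, this leaves only $\mu=0$ and $\mu=(-1,\ldots,-1)$. So the cohomology of $\F\ot O$ has the basis $h_I$, $\theta$. The quotient $O/\fg$ is spanned by $1,x_i,\xi_i$ and has zero differential. Now use the long exact sequence.
\end{proof}

Let $Z$ be the free graded commutative algebra on variables $z_I$, $|I|\geq 2$, of degree $2-|I|$ and weight $|I|-1$. We identify $z_{\{i,j\}}$ with $s_{ij}$ for $i<j$, so that $Z^0=\R[s]$. Let $\vt$ be one more variable, of degree $2-d$ and weight $d-1$. The polyvector fields $h_I$, $|I|\geq 2$, and $\theta$ commute with each other. Hence
$$
\Pi_0=\sum_{|I|\geq 2}z_Ih_I+\vt\theta
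$$
is a Maurer--Cartan element. We let $N$ act on $z_I$ and $\vt$ in such a way that $\Pi_0$ is invariant. Consider the dg algebras
$$
R=\big(Z[\vt]\ot O,\ \delta=[\Pi_0,\ ]\big),\qquad R^\times=R[x_1^{-1},\ldots,x_d^{-1}]/(\vt),
$$
and the natural map $r:R\to R^\times$. The element $j\Pi_0$ defines an $N$-equivariant morphism
$$
\tau: C\longrightarrow R .
$$
It preserves weights if $x_i$ and $\xi_i$ are given the weights $0$ and $-1$. The $T$-invariants are
$$
R^T=\big(Z\ot\Lambda(h_1,\ldots,h_d)\big)\oplus Z\,\vt\theta,\qquad (R^\times)^T=Z\ot\Lambda(h_1,\ldots,h_d).
$$
The differential vanishes on $(R^\times)^T$ and on $Z\vt\theta$. We denote by $\iota:(R^\times)^T\to R^T$ the obvious section of $r$. It is not a chain map, since $\delta h_i=\pm\vt\theta$ in $R$.

\mip
{\bf 3.2. Exponential maps.}
An {\em exponential map}\, on $W$ is a family of formal maps $e_x(u)=x+u+O(u^2)$ from the tangent spaces of $W$ to $W$. Write $u\mapsto e_x(u)-x$ as the flow of a formal vector field $\sum Y_i(x,u)\p/\p u_i$ with $Y_i=O(u^2)$. Its cotangent lift at the point $(x,\xi)$ is the gauge transformation $g_e$ generated by $\sum Y_i(x,u)(\xi_i+\eta_i)$. We put
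$$
j^e\Pi=g_e\cdot j\Pi .
$$
If $e$ depends on parameters, we include differential forms in these parameters among the coefficients.

The element $j^e\Pi$ is characterized by (\ref{taylor}), with Taylor series taken in the formal coordinates given by $e_x$. Hence a change of coordinates on $W$ alters $j^e\Pi$ only by the gauge transformation given by the Jacobian matrix. For a basic cochain $\varphi$, the element $\varphi(j^e\Pi)$ therefore depends only on $e$ and $\Pi$, and not on the coordinates.

On the set $x_1\cdots x_d\neq 0$ we have the $T$-invariant exponential maps
$$
e^0_x(u)=\big(x_i\exp(u_i/x_i)\big)_{i\in[d]},\qquad e^1_x(u)=x+u,\qquad e^\lambda=(1-\lambda)e^0+\lambda e^1 .
$$
The element $j^{e^\lambda}\Pi_0$ defines a $T$-equivariant morphism $\tau_\lambda:C\to R^\times\ot\R[\lambda,d\lambda]$ with $\tau_1=r\tau$.

From now on $f\in C$ denotes the coefficient of $\xi_1\xi_2$. The gauge transformations $g_e$ do not change the components of type $(0,q)$. Hence $\tau_\lambda(f)=r\tau(f)$, which equals $s_{12}x_1x_2$ up to nilpotent terms. So $\tau_\lambda$ extends to $C[f^{-1}]$ once the scalars are extended from $\R[s]$ to $\F$.

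\mip
{\bf 3.2.1. Lemma.} {\em The morphism $\tau_0$ vanishes on $T$-invariant elements of non-zero weight in $C[f^{-1}]$.}

\begin{proof}
The map $e^0$ is the standard exponential map of the coordinates $\log|x_i|$, in which $\sum z_Ih_I$ has constant coefficients. The Jacobian matrix of these coordinates is diagonal. So $j^{e^0}\Pi_0$ has only components of the types $(0,q)$ and diagonal components of type $(1,1)$. A $T$-invariant monomial in the corresponding coefficients and in $f^{-1}$ is a product of coefficients of type $(1,1)$, and so has weight zero.
\end{proof}

{\bf 3.3. The invariant $\chi$.}
Let $\varphi$ be a $T$-invariant cochain of weight $w\neq 0$. Its transgression is
$$
\CS(\varphi)=\int_0^1\tau_\lambda(\varphi)\ \in (R^\times)^T .
$$
The differential of $(R^\times)^T$ is zero, so Stokes' formula and Lemma 3.2.1 give
\begin{equation}\label{stokes}
\CS(\delta\varphi)=r\tau(\varphi).
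\end{equation}
This identity also holds on $C[f^{-1}]^T$, with scalars extended to $\F$. If $\varphi\in C^T$ is a cocycle, then $r\tau(\varphi)=0$ by (\ref{stokes}), and we can define $\chi(\varphi)\in Z$ by
\begin{equation}\label{chi}
\chi(\varphi)\,\vt\theta=\tau(\varphi)-\delta\,\iota\,\CS(\varphi).
\end{equation}
If $\varphi=\delta\psi$ with $\psi\in C^T$, then the right hand side equals $\delta(\tau\psi-\iota r\tau\psi)$, which is zero because $\delta$ vanishes on $Z\vt\theta$. As $\vt\theta$ has degree $2$ and weight $-1$, we have proved the following.

\mip
{\bf 3.3.1. Proposition.} {\em For $w>0$, formula {\rm (\ref{chi})} defines a linear map $\chi$ from the part of weight $w$ in $H^k(C)$ to the part of weight $w+1$ in $Z^{k-2}$.}

\mip
{\bf 3.4. Example: graph cocycles.}
An element of $\grt_1^n$ is represented by a cocycle $\gamma\in\GC_2$, which is a linear combination of graphs with $n+1$ vertices and $2n$ edges. These graphs have no loops and no multiple edges, and all their vertices have valence at least $3$. The associated derivation $\varphi_\gamma$ is obtained by placing $\Pi$ at every vertex and letting every edge act as the contraction of $\p/\p x_i$ with $\p/\p\xi_i$, in both directions. It is a basic cocycle in $C^2$ of weight $n-1$. We use two known facts.
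\begin{itemize}
\item The cocycle $\gamma$ can be chosen so that all its graphs remain connected when any one vertex is removed (\cite{CGV}, \cite[Appendix F]{Wi1}).
\item Let $\mathrm{wh}(\gamma)$ be the coefficient in $\gamma$ of the wheel with $n$ spokes. It depends only on the class of $\gamma$, and it is non-zero for $\sigma_n$ \cite[Proposition 9.1]{Wi1}. For even $n$ the wheel is zero in $\GC_2$, and we put $\mathrm{wh}(\gamma)=0$.
\end{itemize}

\mip
{\bf 3.4.1. Theorem.} {\em There are non-zero constants $c_n$ such that $\chi(\varphi_\gamma)=c_n\,\mathrm{wh}(\gamma)\,(a_1^n+\ldots+a_d^n)$.}

\begin{proof}
The plan is to add a symplectic factor, after which $\pi_s$ can be made affine-linear by a change of coordinates. Since $\chi(\varphi_\gamma)\in\R[s]$, we may give real values to the $s_{ij}$ and put $\vt^2=0$ and $z_I=0$ for $|I|\geq 3$.

{\em Step 1: independence of the exponential map.} Let $M=\R^d\times\R^{2d}$. Denote the new coordinates by $v_k,v'_k$ and the conjugate odd variables by $\zeta_k,\zeta_k'$. Put
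$$
\Pi=\pi_s+\sum_k\zeta_k\zeta_k'+\vt\theta .
$$
This element is invariant under the product of $T$ with the translations of $\R^{2d}$. Extend $e^0$ by the standard exponential map of $\R^{2d}$. For an invariant exponential map $e$ defined on all of $M$, put
$$
X(e)=\varphi_\gamma(j^e\Pi)-\delta_\Pi\int_{e^0}^{e}\varphi_\gamma(j^\bullet\Pi)|_{\vt=0}.
$$
The integral is taken along a path of invariant exponential maps on the set $x_1\cdots x_d\neq 0$. The integrand is closed and takes values in $\Lambda(h,\zeta,\zeta')$, where the differential vanishes for $\vt=0$. Invariant exponential maps form a convex set. Hence the integral is independent of the path, and it is a vector field which extends to $M$.

If $e'$ is another invariant exponential map on $M$, then Stokes' formula on $M$ gives
$$
\varphi_\gamma(j^{e'}\Pi)-\varphi_\gamma(j^e\Pi)=\delta_\Pi\int_e^{e'}\varphi_\gamma(j^\bullet\Pi).
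$$
The last integral has degree $1$. It contains no $\vt$, because the invariant multiples of $\vt$ form the space $\vt\theta\,\Lambda(\zeta,\zeta')$, which lies in degrees at least $2$. Therefore $X(e)=X(e')$.

Take first the standard exponential map of the coordinates $(x,v,v')$. Nothing depends on $v$ or $v'$, so the graphs do not see the summand $\sum\zeta_k\zeta'_k$. Hence $X(e)=\chi(\varphi_\gamma)\vt\theta$.

{\em Step 2: new coordinates.} Keep $v,v'$ and replace $x_i$ by $\tilde x_i=x_i\exp L_i$, where $L_i=v_i-\sum_{k<i}s_{ki}v_k'$. Then $h_i=\tilde x_i\tilde\xi_i$, $\zeta_k=\tilde\zeta_k+h_k$ and $\zeta_k'=\tilde\zeta_k'-\sum_{i>k}s_{ki}h_i$. The summand $\pi_s$ cancels, and with $L=\sum L_i$ we get
$$
\Pi=\sum_k\Big(\tilde\zeta_k\tilde\zeta'_k+h_k\tilde\zeta_k'-\sum_{i>k}s_{ki}\tilde\zeta_kh_i\Big)+\vt\,\exp(L)\,\tilde\xi_1\cdots\tilde\xi_d .
$$
The functions $\tilde x_i$ Poisson commute, so $\{L_k,L_i\}=-s_{ki}$ and $\{L,\tilde x_i\}=a_i\tilde x_i$. We now compute $X(\tilde e)$ for the standard exponential map $\tilde e$ of the new coordinates, using the straight path in these coordinates.

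For $\vt=0$, no component of $j^\bullet\Pi$ along this path depends on the fibre coordinates in the directions $v,v'$. As $\varphi_\gamma$ is invariant under rescalings of these directions, it sees only the components which are also free of the conjugate odd fibre coordinates. The coefficients of these components lie in the ideal generated by $\tilde\zeta,\tilde\zeta'$ and $d\lambda$. This is clear for $j\Pi$, and it holds for the gauge term because $\delta_\Pi\tilde x_i$ and $\delta_\Pi\tilde\xi_i$ lie in that ideal. The integrand thus lies in the $(n+1)$-st power of the ideal. It has degree $2$, so it vanishes. Hence $X(\tilde e)$ is the value of $\varphi_\gamma$ on $\Pi$, computed in the new coordinates.

{\em Step 3: only wheels contribute.} By Step 1 this value is a multiple of $\vt\theta$. In a contributing graph, one vertex (the hub) therefore carries $\vt\theta$, the other $n$ vertices carry the bivector, and all the variables $\tilde\zeta,\tilde\zeta'$ are differentiated away. Only the hub depends on $v,v'$, and there are no multiple edges. So each of the other vertices is joined to the hub by exactly one edge, and this edge turns the bivector into the linear vector field $\pm\sum a_ih_i$.

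The remaining $n$ edges join these $n$ linear vector fields, and each of them accepts at most two edges. They therefore form a union of cycles. There is only one cycle, because the graph stays connected when the hub is removed. So the graph is the wheel, and each choice of a hub and of an orientation of the rim contributes $\pm\sum a_i^n\,\vt\theta$. These choices are permuted transitively by the automorphisms of the wheel. For odd $n$ the automorphisms act on the edges by even permutations, so all the contributions have the same sign.
\end{proof}

\section{Cocycles supported on quadratic singularities}

We now construct cocycles with prescribed $\chi$. They come from the local cohomology of $C$ along a locus on which the $1$-jet of the bivector vanishes. This local cohomology is finite over the ring of invariants of quadratic bivectors, and we shall compute it near a generic $\pi_s$.

\mip
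{\bf 4.1. A twisted de Rham complex.}
Let $y_1,\ldots,y_m\in C$ be all the coefficients of the types
$$
(0,2),\quad (1,2),\quad (2,0),\quad (3,0),\quad (4,0).
$$
They are even, they span a $G$-module, and $f$ is one of them. Let $\om_1,\ldots,\om_m$ be dual variables, with the opposite degrees and weights, and let $\Omega=\R[\om_i,d\om_i]$ be their de Rham algebra. For a dg $C$-module $M$ put
$$
\Gamma(M)=M\ot\Omega,\qquad D=\delta+\delta\Big(\sum_i\om_iy_i\Big),
$$
where $\delta$ is the differential of the tensor product and the second term acts by multiplication. Setting $\om=d\om=0$ defines a chain map $\ve:\Gamma(M)\to M$. The only part of $D$ which raises the number of factors $d\om$ is the Koszul differential
$$
\kappa=\sum_i d\om_i\Big(\frac{\p}{\p\om_i}+y_i\Big).
$$
That number is at most $m$. Filtering by the degree minus that number, we get a convergent spectral sequence which starts from the cohomology of $\kappa$.

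\mip
{\bf 4.1.1. Lemma.} {\em {\rm (a)} If some $y_i$ acts invertibly on $M$, then $\Gamma(M)$ is acyclic.

{\rm (b)} If all the $y_i$ act locally nilpotently on $M$, then $\ve$ is a quasi-isomorphism.}

\begin{proof}
(a) The operator $\p/\p\om_i+y_i$ is invertible, so $\kappa$ is acyclic.

(b) The multiplication by $\exp(\sum\om_iy_i)$ is well defined, is compatible with $\ve$, and transforms $D$ into $\delta$. Now apply the Poincar\'e lemma.
\end{proof}

{\bf 4.2. The invariant $\chi$ as a residue.}
A subscript $\F$ indicates the extension of scalars from $\R[s]$ to $\F$. We regard $R_\F$ and $R_\F^\times$ as $C$-modules via $\tau$. By Lemma 4.1.1(a) the complex $\Gamma(R^\times_\F)$ is acyclic. So there is an $\F$-linear, $\bS_d$-equivariant map
$$
\Res:\ H(\Gamma(R_\F))^T\cong H(\Gamma(R_\F),\Gamma(R^\times_\F))^T\stackrel{\ve}{\longrightarrow}H(R_\F,R_\F^\times)^T=Z_\F\,\vt\theta\cong Z_\F .
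$$

\mip
{\bf 4.2.1. Lemma.} {\em {\rm (a)} The map $\Res$ is bijective.

{\rm (b)} If $\alpha\in\Gamma(C)^T$ is a cocycle of non-zero weight, then $\chi(\ve\alpha)=\Res(\tau\alpha)$.}

\begin{proof}
(a) Let $\check R$ be the \v Cech complex of $R_\F$ for the sets $x_i\neq 0$. Its terms are the algebras $R_J=R_\F[x_i^{-1}: i\in J]$ with $J\neq\emptyset$. We first show that $R^\times_\F$ may be replaced by $\check R$ in the definition of $\Res$.

The image under $\tau$ of the coefficient of $x_j\xi_i\xi_j$ is $\pm s_{ij}x_i$ modulo the nilpotent ideal $(\xi)$. Hence every $\Gamma(R_J)$ is acyclic, and so is $\Gamma(\check R)$.

The maps $R_J^T\to(R^\times_\F)^T$ are surjective. Filter their kernels by the number of factors $\vt$ and $z_I$ with $|I|\geq 3$; this filtration is finite in each degree. The graded pieces are sums of parts of multidegree $(-l,\ldots,-l)$, $l\geq 1$, in $\F[x,\xi][x_i^{-1}:i\in J]$. Such a part is a free module over the exterior algebra on the $h_i$ with $i\in J$, and $\p$ acts on it as $\pm l\sum_{i\in J}a_ih_i$. It is therefore acyclic. It follows that the composition $\check R\to R_{\{1\}}\to R^\times_\F$ is a quasi-isomorphism on $T$-invariants.

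It remains to show that $\ve:H(\Gamma(R_\F),\Gamma(\check R))\to H(R_\F,\check R)$ is bijective. The augmented \v Cech complex is a finite resolution, by dg $C$-modules, of the local cohomology module $M=H^d_{(x_1,\ldots,x_d)}(R_\F)$. So, up to a shift, our map is $\ve:H(\Gamma(M))\to H(M)$. All the elements $\tau(y_i)$ lie in the ideal $(x,\xi)$; here we use that $d\geq 3$. They therefore act locally nilpotently on $M$, and Lemma 4.1.1(b) applies.

(b) By Lemma 4.1.1(a) we have $\alpha=D\beta$ in $\Gamma(C[f^{-1}])^T$, where $\beta$ has the same weight as $\alpha$. Put $\varphi=\ve\alpha$ and $\psi=\ve\beta$, so that $\varphi=\delta\psi$. By definition, $\Res(\tau\alpha)$ is the class of the relative cocycle $(\tau\varphi,r\tau\psi)$, which corresponds to $\tau\varphi-\delta\iota\,r\tau\psi\in Z_\F\vt\theta$. Finally, $r\tau\psi=\CS(\varphi)$ by (\ref{stokes}).
\end{proof}

{\bf 4.3. Basic elements and the length filtration.}
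The group $G$ acts on $C\ot\Omega$, the Lie algebra $\gl_d$ acts on both factors by contractions, and $\sum\om_iy_i$ is basic. Let $\sC\subset\Gamma(C)$ be the basic subcomplex, and put $\sR=\Gamma(R_\F)^N$. The map $\ve$ sends $\sC$ to basic cochains, and we have a chain map
$$
\tau:\sC\longrightarrow\sR .
$$
In view of Lemma 4.2.1, our task is to show that $\tau$ has a large image in cohomology.

Let $C'$ be the algebra generated by the coefficients of all types other than $(1,1)$. The coefficients of type $(1,1)$ form a connection, and setting them to zero identifies $\sC$ with $(C'\ot\Omega)^G$. The inverse map replaces $d\om_i$ by its covariant differential. In these terms $D$ is given by the same formula as before, with the coefficients of type $(1,1)$ set to zero, plus a curvature term. The latter is a derivation which sends $d\om_i$ to a sum of products $\om_jcc'$, where $c$ and $c'$ have the types $(2,0)$ and $(0,2)$.

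We define a further grading, the {\em length}. A coefficient of type $(p,q)$ has length $1$ if $p\neq q$ and length $0$ if $p=q$. The variables $\om_i,d\om_i$ have length $-1$. In $R_\F$ the variables $x_i,\xi_i,\vt$ have length $1$, and $Z_\F$ has length $0$. Neither $D$ nor $\tau$ decreases the length. So the spans $\cF^\ell$ of monomials of length at least $\ell$ form exhaustive decreasing filtrations of the complexes $\sC$ and $\sR$, and $\tau$ is a filtered map.

In $\gr\sC$ the curvature term disappears, and $\delta$ retains only the brackets in which at least one argument has a type $(q,q)$ with $q\geq 2$. In particular it vanishes on the algebra $B$ generated by the coefficients of type $(2,2)$. Thus $\gr\sC$ is a complex of modules over $B^G$, the ring of invariants of quadratic bivectors. In $\gr\sR$ the differential of $R_\F$ disappears. The map $\gr\tau$ is the identity on $\Omega$, and it substitutes for $\Pi$ the terms of length at most $1$ in $j\Pi_0$.

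\mip
{\bf 4.3.1. Lemma.} {\em {\rm (a)} In each degree, the cohomology of $(\sC,\kappa)$ has the form $(B\ot V)^G$ with a finite-dimensional $G$-module $V$. It is represented by multiples of $d\om_1\cdots d\om_m$.

{\rm (b)} For each $k$ one has $H^k(\cF^\ell\sC)=H^k(\cF^\ell\sR)=0$ for all large $\ell$.}

\begin{proof}
(a) Filtering by the degree in $y$, we see that the cohomology of $\kappa$ on $\R[y]\ot\Omega$ is $\R[\om]\,d\om_1\cdots d\om_m$. So the cohomology of $(\sC,\kappa)$ is the space of invariant multiples of $d\om_1\cdots d\om_m$ which contain no $y_i$.

Give a coefficient of type $(p,q)$ the number
$$
\nu=3p+4q-14=3(p-q)-7(2-q),
$$
and put $\nu(\om_i)=-\nu(y_i)$ and $\nu(d\om_i)=-\nu(y_i)-7$. Then $\nu=-7k$ on every $T$-invariant monomial of degree $k$. The $y_i$ are exactly the even coefficients with $\nu<0$, and the generators of $B$ are exactly the even coefficients with $\nu=0$. All the other even variables, including the $\om_i$, have $\nu>0$. Only finitely many variables have $\nu$ below a given bound. Hence, up to factors from $B$, only finitely many monomials occur in degree $k$.

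(b) The differential $\kappa$ preserves the length in $\sC$, and by (a) the length of its cohomology is bounded in each degree. This proves the claim for $\sC$.

For $\sR$, number the $y_i$ in such a way that $\tau(y_i)\in\F^\times x_i+(\xi)$ for $i\leq d$. Use first the number of factors $d\om_1,\ldots,d\om_d$, and then the number of factors $\xi$. These two finite filtrations reduce $D$ to the Koszul differential of $d$ operators $\p/\p\om_i\pm s_{ij}x_i$. That differential preserves the length, and its cohomology is represented by elements which contain no $x_i$. The length of such elements is bounded above in each degree, because $\vt$ has negative degree and all the generators of positive degree are odd.
\end{proof}

{\bf 4.4. Comparison at a generic log-canonical bivector.}
Let $\fq\subset B^G$ be the prime ideal of invariants which vanish on all the bivectors $\pi_s$. The ring $B^G$ acts on $\gr\sR$ through the evaluation at $\pi_s$, so the elements outside $\fq$ act invertibly.

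\mip
{\bf 4.4.1. Proposition.} {\em The map $\gr\tau:(\gr\sC)_\fq\to\gr\sR$ is a quasi-isomorphism.}

\begin{proof}
{\em Step 1: restriction to a slice.} Let $Y$ be the space of quadratic bivectors. The curl $\Delta=\sum\p^2/\p x_i\p\xi_i$ is a $G$-equivariant map $Y\to\gl_d$, and $\Delta\pi_s=\pm\sum a_ih_i$. Let $P_0\in B^G$ be the discriminant of the characteristic polynomial of the curl. The $a_i$ are distinct, so $P_0\notin\fq$.

The bivectors with diagonal curl form a subspace $\fs\oplus\fn$, where $\fs=\{\pi_s\}$ and $\fn$ is the part of non-zero multidegree. The variety of regular semisimple matrices is induced from the $N$-variety of regular diagonal matrices. Hence $Y=G\times_N(\fs\oplus\fn)$ over the set $P_0\neq 0$. Invert $P_0$, and then invert all non-zero $\bS_d$-invariant polynomials in $s$, regarded as functions on $\fs\oplus\fn$. None of these elements lies in the extension of $\fq$. After this, the ring $B^G$ becomes the graded Noetherian ring $\F[\fn]^N$, and $\fq$ becomes its ideal $\fm$ of elements of positive degree. The complex $\gr\sC$ becomes
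$$
K=\big(\F[\fg']\ot\Omega\big)^N .
$$
Here $\fg'$ is the sum of $\fn$ and of all the types other than $(1,1)$ and $(2,2)$, and $\F[\fg']$ is the free graded commutative algebra on the corresponding coefficients.

{\em Step 2: linearization.} Let $M^jK$ be spanned by the monomials with at least $j$ coefficients of the types $(q,q)$, the coordinates on $\fn$ included. Let $M^j\gr\sR$ be spanned by the monomials with at least $j$ factors $z_I$, $|I|\geq 3$. These are subcomplexes because $[\pi_s,\pi_s]=0$, and $\gr\tau$ respects them. On the associated graded of $K$ the differential $\delta$ of $\F[\fg']$ is linear, and is dual to $\p$.

For $i\neq j$ one has $\Delta\p(x_i\xi_j)=\pm(a_i-a_j)x_i\xi_j$. Hence, over $\F$, the complex $\fg$ is the direct sum of $\fg'$ and $\gl_d\oplus\fs\oplus\p\gl_d$. By Lemma 3.1.1 there is a decomposition, compatible with types,
$$
\F\ot\fg'=H\oplus U\oplus\p U,\qquad H=\mathrm{span}\{h_I\ (|I|\geq 3),\ \theta,\ \p x_i,\ \p\xi_i\},
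$$
with $\p$ injective on $U$. The elements $\p x_i$ and $\p\xi_i$ are, up to sign, the first derivatives of $\pi_s$. So the map induced by $\gr\tau$ on the associated graded complexes is the restriction of functions to $H$, on which $z_I,\vt,\pm\xi_i,\pm x_i$ are coordinates.

None of the types of the $y_i$ occurs in $\p\fg$. Hence the $y_i$ are closed for the linear differential, and we can write $y_i=y_i^H+\delta\tilde y_i$, where $y_i^H$ is a linear form on $H$ and $\tilde y_i$ is a linear form on $\p U$. The twisting term in $D$ is $\sum d\om_i(y_i^H+\delta\tilde y_i)$. Its second summand is removed by conjugation with the polynomial $\exp(\sum d\om_i\tilde y_i)$, which restricts to $1$ on $H$. After this conjugation, $\F[\fg']\ot\Omega$ is the tensor product of the twisted complex $\F[H]\ot\Omega$ with the contractible algebra $\F[U\oplus\p U]$. So the restriction to $H$ is a quasi-isomorphism, and it remains one on $N$-invariants. We conclude that
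\begin{equation}\label{trunc}
H^k(K/M^jK)\cong H^k(\gr\sR/M^j\gr\sR)\qquad\text{for all } j,k .
\end{equation}

{\em Step 3: passage to the limit.} The $z_I$ with $|I|\geq 3$ have negative degrees. So in each degree $M^j\gr\sR=0$ for large $j$, and the right hand side of (\ref{trunc}) stabilizes to $H^k(\gr\sR)$.

By Lemma 4.3.1(a), the projection of $K$ onto its $\kappa$-cohomology is a filtered quasi-isomorphism onto a complex of finitely generated graded $\F[\fn]^N$-modules. On each of these modules the filtration $M^j$ defines the $\fm$-adic topology. Completion is exact on finitely generated modules, and inverse limits are exact on systems of modules of finite length. Hence the limit of the left hand side of (\ref{trunc}) is the $\fm$-adic completion of the finitely generated module $H^k(K)$. This completion is isomorphic to $H^k(\gr\sR)$, and so is annihilated by $\fm$. It therefore coincides with the localization $H^k(K)_\fm$.
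\end{proof}

{\bf 4.5. The existence theorem.}
The differential of $\sC$ is not $B^G$-linear, so we cannot localize $\sC$ itself. We get around this with a second exponential twist.

\mip
{\bf 4.5.1. Theorem.} {\em Let $d\geq 3$ and $k\leq 2$. There is a non-zero homogeneous polynomial $P\in\R[s]^{\bS_d}$ with the following property: for every homogeneous $Q\in(Z^{k-2})^{\bS_d}$ there is a basic cocycle $\varphi\in C^k$ of positive weight such that $\chi(\varphi)=PQ$.}

\begin{proof}
Let $P_1,\ldots,P_b$ be generators of the algebra $B^G$. Adjoin closed variables $t_1,\ldots,t_b$ of degree and length zero, and equip $\sC[t]$ and $\sR[t]$ with the differential $D+\sum t_j\,\delta P_j$. On $\sR[t]$ the element $P_j$ acts as $\tau(P_j)$. The operators
$$
X_j=P_j+\frac{\p}{\p t_j}
$$
commute with each other and with this differential. So $\tau:\sC[t]\to\sR[t]$ is a map of filtered complexes of $\R[X]$-modules. For $g\in\R[X]$ put $\bar g=g(P_1(\pi_s),\ldots,P_b(\pi_s))$, and let $\fp$ be the prime ideal $\{g:\bar g=0\}$.

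We claim that the cone of this map is acyclic after localization at $\fp$. The elements $\delta P_j$ have positive length, so the associated graded of the cone is $\mathrm{Cone}(\gr\tau)[t]$. This complex has an exhaustive increasing filtration by the degree in $t$, and $X_j$ acts as $P_j$ on the graded pieces. By Proposition 4.4.1 it is acyclic at $\fp$. Hence the quotient of the cone by any $\cF^\ell$ is acyclic at $\fp$. The new term in the differential contains no $d\om$, so the proof of Lemma 4.3.1(b) applies without change. It shows that $\cF^\ell$ of the cone has no cohomology in a given degree when $\ell$ is large. This proves the claim.

Now let $Q\in(Z^{k-2})^{\bS_d}$. By Lemma 4.2.1(a) there is a cocycle $\beta\in\sR^k$ with $\Res\,\beta=Q$. Write $\tau(P_j)=P_j(\pi_s)+P_j'$. The elements $P_j'$ are $N$-invariant and lie in the nilpotent ideal $(\xi)$. Hence
$$
\tilde\beta=\exp\Big(-\sum_j t_jP_j'\Big)\beta
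$$
is a cocycle in $\sR[t]$, and $g(X)\tilde\beta=\bar g\,\tilde\beta$ for every $g\in\R[X]$. By the claim there are $g_Q\notin\fp$ and a cocycle $\alpha\in\sC[t]$ such that $\tau\alpha$ is cohomologous to $\bar g_Q\tilde\beta$. For every $g\in\R[X]$ the element $\alpha_g=(g(X)\alpha)|_{t=0}$ is then a cocycle in $\sC^k$, and
\begin{equation}\label{values}
\Res(\tau\alpha_g)=\bar g\,\bar g_Q\,Q .
\end{equation}

The ring $\R[s]$ is finite over its subring $\bar B=\{\bar g: g\in\R[X]\}$. Indeed, a quadratic bivector with coefficient tensor $\pi^{kl}_{ij}$ defines, $G$-equivariantly, the endomorphism $A\mapsto\big(\sum_{j,k}\pi^{kl}_{ij}A^j_k\big)$ of $\gl_d$. For $\pi_s$ the off-diagonal matrix units are eigenvectors, and their eigenvalues are the $s_{ij}$ up to a common non-zero constant. So the $s_{ij}$ are integral over $\bar B$.

Thus $(Z^{k-2})^{\bS_d}$ is a finitely generated $\bar B$-module. Apply (\ref{values}) to a finite set of generators $Q$, and let $P$ be the product of the corresponding polynomials $\bar g_Q$. Then $\Res\,\tau(H^k(\sC))$ contains $P\cdot(Z^{k-2})^{\bS_d}$. The complex $\sC$ is graded by weight, and $\Res\circ\tau$ raises the weight by one. So we may replace $P$ by a non-zero homogeneous component and, after multiplying it by $\sum a_i^2$, assume that $\deg P\geq 2$. For homogeneous $Q$ we then have $PQ=\Res(\tau\alpha')$ with a cocycle $\alpha'\in\sC^k$ of positive weight. By Lemma 4.2.1(b) the basic cocycle $\varphi=\ve\alpha'$ satisfies $\chi(\varphi)=PQ$.
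\end{proof}

{\bf 4.6. Example: dimension three.}
For $d=3$ one can take for the $y_i$ only the twelve coefficients of the types $(0,2)$ and $(1,2)$, and use $\nu=p-q$ in Lemma 4.3.1, with $\nu(d\om_i)=\nu(\om_i)$. Invariant monomials have $\nu=0$, while $\nu(d\om_1\cdots d\om_{12})=15$. The only variables with $\nu<0$ other than the $y_i$ are the ten odd coefficients $c_1,\ldots,c_{10}$ of the $2$-jet of the trivector, and their product has $\nu=-15$. So the $\kappa$-cohomology of $\sC$ vanishes above degree $2$, and for every homogeneous $Q\in B^G$ there is a cocycle
$$
\alpha_Q=Q\;c_1\cdots c_{10}\;d\om_1\cdots d\om_{12}+(\text{terms with fewer } d\om)\ \in\ \cF^{-2}\sC^2
$$
of weight $8+\deg Q$.

To find $\chi(\ve\alpha_Q)$, pass to the coordinates of Step 2 in \S 4.4. This multiplies the displayed term by the torsion of $\p$ on the multidegrees $\mu\neq(-1,-1,-1)$ of $O$ with $\sum\mu_i<0$. The multidegrees $(-1,-1,0)$ and $(-1,-1,1)$ each contribute $\pm a_3$, the multidegree $(-1,0,0)$ contributes $\pm1$, and similarly for their permutations. So the class of $\tau\alpha_Q$ has the leading term $\pm(a_1a_2a_3)^2Q(\pi_s)\,\vt\,d\om_1d\om_2d\om_3$, where $\om_i$ is now dual to $x_i$. In the \v Cech complex of Lemma 4.2.1, each factor $d\om_i$ corresponds to $x_i^{-1}$, and $\p x_i^{-1}$ contributes $\pm a_i\xi_i$ in multidegree $(-1,-1,-1)$. Terms of greater length do not matter, since $H^3_{(x)}(R_\F)^T=Z_\F\,\vt/x_1x_2x_3$ lies in length $-2$. Therefore
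$$
\chi(\ve\alpha_Q)=\pm(a_1a_2a_3)^3\,Q(\pi_s).
$$
On the plane $a_1+a_2+a_3=0$ the polynomials $(a_1a_2a_3)^3$ and $\sum a_i^9$ are linearly independent. So $\ve\alpha_1$ defines a class in $\fa_3^9$ which does not come from $\grt_1$. This example is not used below.

\section{Exotic automorphisms and formality morphisms}

{\bf 5.1. Proof of the Main Theorem.}
(i) We show in the Appendix that for $d\leq 2$ the cohomology of $C$ lies in weight $0$ and in degrees $0$ and $1$. By Proposition 2.2.1 the space $H^2(\Def_d)$ is then spanned by $E$, which has arity $1$. Hence $\fa_d=0$.

(ii) As $s$ varies, the vector $(a_1,\ldots,a_d)$ runs over the hyperplane $\sum a_i=0$. At the point $(1,1,-2,0,\ldots,0)$ one has $\sum a_i^n=2-2^n\neq 0$ for odd $n\geq 3$. So $\chi(\rho_d(\sigma_n))\neq 0$ by Theorem 3.4.1.

(iii) By Brown's theorem \cite{Br}, $\grt_1$ contains a free Lie algebra with one generator in each odd weight $n\geq 3$. So $\dim\grt_1^n$ grows exponentially, whereas $\dim\fa_d^n$ does not, by Proposition 2.3.1.

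(iv) By Theorem 4.5.1 with $k=2$, the values of $\chi$ on basic cocycles of weight $n-1$ contain the part of degree $n$ in $P\cdot\R[s]^{\bS_d}$. The ring $\R[s]^{\bS_d}$ is a finitely generated graded domain of Krull dimension $d(d-1)/2$. It contains the non-zero elements $\sum a_i^2$ and $\sum a_i^3$ of coprime degrees. Hence the dimension of that part is at least a positive constant times $n^{d(d-1)/2-1}$ for all large $n$. By Theorem 3.4.1 the values of $\chi$ on $\rho_d(\grt_1^n)$ span a space of dimension at most $1$. This gives the bound, and basic cocycles have the properties listed in (iv).

The assertion about arbitrary homotopies follows from Proposition 2.2.1. \hfill$\Box$

\mip
{\bf 5.2. Formality morphisms in a fixed dimension.}
By a {\em formality morphism}\, we mean a $\Lie$ morphism from $\Tp(\R^d)$ to the Hochschild complex ${\mathcal D}_{poly}(\R^d)$ which has polydifferential components and starts with the Hochschild--Kostant--Rosenberg map. It is {\em stable}\, if it is given by Kontsevich graphs whose weights define a formality morphism in all dimensions at once \cite{Do}. Stable morphisms form a single $GRT_1$-orbit up to homotopy \cite{Do,Wi1}; they are the ones which correspond to Drinfeld associators.

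Kontsevich's conditions for globalization \cite{Ko2} are that the components be equivariant under affine transformations, and that the higher components vanish if one argument is a linear vector field or if all arguments are vector fields.

\mip
{\bf 5.2.1. Corollary.} {\em For $d\leq 2$ all formality morphisms are homotopic. For every $d\geq 3$ there is an infinite-dimensional family of pairwise non-homotopic formality morphisms which satisfy Kontsevich's conditions for globalization and are not homotopic to stable ones.}

\begin{proof}
Let $\cU$ be Kontsevich's morphism. The Hochschild complex has a $C^\infty(\R^d)$-linear contraction onto $\Tp(\R^d)$, so $\cU$ has a homotopy inverse given by local formulae. Hence $F\mapsto\cU\circ F$ is a bijection from $\Aut_d$ to the set of homotopy classes of formality morphisms. The stable ones correspond to $\exp\rho_d(\grt_1)$. The first claim now follows from part (i) of the Main Theorem.

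For the second claim, take $F=\exp\varphi$, where $\varphi$ is a sum of cocycles as in part (iv) with $n\geq 2$, and the class of $\varphi$ is not in $\rho_d(\grt_1)$. The higher components of $F$ are affine equivariant and vanish on linear vector fields. They also vanish on collections of vector fields, because $F_2=0$ and the value of $F_k$ on such a collection has degree $2-k$. Therefore $\cU\circ F$ inherits Kontsevich's conditions from $\cU$.
\end{proof}

The same properties of $F$ allow one to apply Jost's construction \cite{Jo}. So the new automorphisms extend to the Schouten algebra of every smooth manifold of dimension $d$.

\mip
{\bf 5.3. Cohomology in other degrees.}
The graph complex has no cohomology in negative degrees \cite{Wi1}. Nothing of this kind is true in a fixed dimension.

\mip
{\bf 5.3.1. Corollary.} {\em For $d\geq 4$ the space $H^k(\Def_d)$ is infinite-dimensional for every $k\in{\mathbb Z}$. For $d=3$ it is infinite-dimensional for every $k\geq 1$.}

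\begin{proof}
The variable $z_{\{1,2,3\}}$ has degree $-1$, and $z_{\{1,2,3,4\}}$ has degree $-2$. So $Z^{k-2}\neq 0$ for all $k\leq 2$ if $d\geq 4$, and for $k=1,2$ if $d=3$. The group $\bS_d$ acts faithfully on $\F$, so by Galois descent $Z_\F^{k-2}$ has non-zero invariants in these cases. Clearing denominators, we see that $(Z^{k-2})^{\bS_d}$ is infinite-dimensional. By Theorem 4.5.1 so is $H^k(C)$. It remains to multiply by powers of $E$ and use Proposition 2.2.1.
\end{proof}

We have not determined $\Aut_d$ or the kernel of $\rho_d$ completely for $d\geq 3$. Nor do we claim that the new automorphisms change the gauge class of an individual Poisson bivector: the invariant $\chi$ measures their effect on the pair $(\pi_s,\theta)$.

\bigskip
\begin{center}
{\sc Appendix: Dimensions one and two}
\end{center}
\mip

{\bf Theorem A.} {\em For $d\leq 2$ the cohomology of $C$ lies in weight $0$ and in degrees $0$ and $1$.}

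\begin{proof}
We assign to each coefficient the multidegree of its monomial. For $d=1$ every coefficient except that of $x\xi$ has positive multidegree. So $C^T$ is an exterior algebra on one generator of degree $1$ and weight $0$.

Let $d=2$. The only coefficients with $p<q$ are those of $\xi_1\xi_2$, $x_1\xi_1\xi_2$ and $x_2\xi_1\xi_2$; call them $f,f_1,f_2$. Define dg modules $C_1,C_2,C_3$ by the exact sequences
$$
0\to C\to C[f^{-1}]\to C_1\to 0,\qquad 0\to C_i\to C_i[f_i^{-1}]\to C_{i+1}\to 0\quad (i=1,2).
$$
The module $C_3$ is spanned by the monomials in which $f,f_1,f_2$ all have negative exponents. They have $\sum(p-q)>0$, so $C_3^T=0$.

Next we show that $C_i[f_i^{-1}]^T$ is acyclic for $i=1,2$. The sum of the numbers $3p+q-5$ over a $T$-invariant monomial is determined by its degree and its weight. This number is zero for $f_1$ and $f_2$, and it is positive for $f^{-1}$ and for all the other even coefficients. The exponents of $f_1$ and $f_2$ are determined by the other exponents, by $T$-invariance. So the complex is finite-dimensional in each degree and weight.

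Filter it by the total exponent of the variables other than $f_i$. The associated graded differential is linear over $\R[f_i^{\pm1}]$ and is dual to $f_i[x_i\xi_1\xi_2,\ ]$. Let $\mu_i$ be the $i$-th component of the multidegree, and let $j\neq i$. The monomials of $\fg$ with $\mu_i<0$ are $\xi_1\xi_2$ and the pairs
$$
x_j^k\xi_i,\qquad x_j^k\xi_1\xi_2=\pm[x_i\xi_1\xi_2,\,x_j^k\xi_i]\qquad(k\geq 1).
$$
Before taking $T$-invariants, the associated graded complex is therefore a tensor product of factors of three kinds:
\begin{itemize}
\item an algebra generated by variables with $\mu_i\geq 0$;
\item the space $f^{-1}\R[f^{-1}]$, on which $\mu_i>0$;
\item polynomial de Rham complexes of lines, one of which is replaced by its local cohomology at the origin when $i=2$.
\end{itemize}
The cohomology of the factors of the third kind has $\mu_i=0$, and so has $f_i$. Hence $\mu_i>0$ on the whole cohomology, and there are no $T$-invariant classes.

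It follows that $H(C)=H(C[f^{-1}]^T)$. This last complex is also finite-dimensional in each degree and weight, because $2p+q-2$ vanishes on $f$ and is positive on all the other coefficients. Filter it by the number of factors other than $f^{\pm1}$. The associated graded differential is dual to $f[\xi_1\xi_2,\ ]$ acting on $\fg/\R\xi_1\xi_2$. The complex $(\fg,[\xi_1\xi_2,\ ])$ is the part of total order at least $2$ in the polynomial de Rham complex of the plane, so it is acyclic. Hence the cohomology of $\fg/\R\xi_1\xi_2$ is spanned by $h_1+h_2$. The $T$-invariant cohomology of the associated graded complex is thus an exterior algebra on one generator of degree $1$ and weight $0$.
\end{proof}

\end{document}
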